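# Anomalous dissipation for the unforced Navier–Stokes equations on the three-torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a datum $u_0\in H^s(\mathbb T^3)$, $s>0$, whose unique Leray–Hopf solutions, with no external force, dissipate all but an arbitrarily small fraction of their energy in a fixed time, along a sequence of viscosities tending to zero. With smooth data converging strongly to $u_0$, the same holds for all small viscosities. The datum is an infinite train of self-propelled vortex dipoles that stirs the third velocity component.

## 1. Introduction

On $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ consider

$$\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \operatorname{div}u=0. \tag{1.1}$$

The zeroth law of turbulence asserts that $\nu\int_0^T\|\nabla u\|_2^2\,dt$ can stay bounded below as $\nu\to0$. If the data oscillate at scale $\sqrt\nu$, even the heat equation does this. Bruè and De Lellis [2, §1] therefore formulate the problem with data that are precompact in $L^2$ and a force confined to finitely many Fourier modes. They note that no example is known in this framework. To my knowledge the problem has remained open.

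**Best previous results.**

- *With a force.* Bruè and De Lellis [2] proved anomalous dissipation with $\nu$-dependent forces bounded in $C_tC^\alpha_x$, $\alpha<1$. Later work reached Onsager-critical regularity, total dissipation and other geometries [3–6]. These forces act at arbitrarily small scales.
- *Without a force.* Jeong and Yoneda [7] proved enhanced dissipation, with lower bounds that tend to zero with $\nu$.
- *Passive scalars.* Anomalous dissipation is known for prescribed drifts [1, 8–10, 12] and for weak Euler solutions built by convex integration [11]. Convex integration solutions are not known to be limits of Leray–Hopf solutions; see [5].

We settle the problem with zero force.

**Theorem.** *There are $s>0$ and $T\in(0,1)$ with the following property. For every $\delta\in(0,1)$ there are a nonzero divergence-free $u_0\in H^s(\mathbb T^3)$ and a sequence $\nu_k\downarrow0$ such that:*

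1. *(Fixed datum.) For each $\nu>0$ the Leray–Hopf solution $u^\nu$ of (1.1) with datum $u_0$ is unique and is smooth for $t>0$. For every $\nu\in\bigcup_{k\ge1}[\nu_k^k,\nu_k]$,*
$$2\nu\int_0^T\|\nabla u^\nu\|_2^2\,dt\ge(1-\delta)\|u_0\|_2^2. \tag{1.2}$$
2. *(All viscosities.) There are smooth data $u_0^\nu\to u_0$ in $H^s$ whose solutions are global, smooth, and satisfy (1.2) for every $\nu\le\nu_1$.*
3. *(Inviscid limit.) A subsequence of the solutions $u^{\nu_k}$ in part 1 converges in $C([0,T];L^2_{\rm weak})$ to a weak solution $u$ of the unforced Euler equations with $\|u(T)\|_2^2\le\delta\|u_0\|_2^2$.*

For these data the Stokes equations dissipate only $O(\nu^s)$, so the effect is nonlinear. The datum $u_0$ is not smooth; a smooth example would force an Euler blow-up [2]. For the fixed datum I make no claim about viscosities outside the stated intervals.

**Method.** The construction resembles that of Hess-Childs and Rowan [1], from whom we take the idea of leaving the finest scales untracked. They obtain total dissipation from a hierarchy of stirring stages that accumulates in finite time. Each stage equals an explicit ideal operation up to a power-saving error, the errors are summable, and stages below the diffusive cutoff are not tracked.

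Their stages are switched on and off by hand. Here each stage is a cluster of fast vortex dipoles that propels itself through the fluid, so the ordering in time becomes an ordering in space. Circulations $\Gamma_j$ cost energy roughly $\sum\Gamma_j^2$ but produce shear of order $\sum|\Gamma_j|$. Infinitely many strong shears therefore cost finite energy.

We also use the $2\frac12$-dimensional reduction as in [2, 7], hyperbolicity of alternating shears as in [9], and Darwin's drift [16]. The energy method for vortex cores is close in spirit to Meyer's inviscid work [13]. Lemma 2 uses a device of Yan and Yao [14].

## 2. The initial datum

A field $u=(v,\theta)$ independent of $x_3$ solves (1.1) if $v$ solves the two-dimensional Navier–Stokes equations and

$$\partial_t\theta+v\cdot\nabla\theta=\nu\Delta\theta .$$

For $L^2$ data this solution is global, is smooth for $t>0$, and satisfies the energy equality.

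It is also the only Leray–Hopf solution, by the argument of [15]. If $U$ is its difference from another one, Ladyzhenskaya's inequality on horizontal slices gives $|\int(U\cdot\nabla u)\cdot U|\le C\|\nabla u\|_2\|U\|_2\|U\|_{H^1}$. The relative energy inequality and Gronwall's lemma then give $U=0$.

### Notation

Write planar points and vectors as complex numbers $z=x+iy$, and put $\nabla^\perp=(-\partial_y,\partial_x)$. Let $G$ be the Green function of $\Delta$ on $\mathbb T^2$, and let $\mathcal K=\nabla^\perp G$.

The kernel $\mathcal K$ is odd, and $\mathcal K(z)-i/(2\pi\bar z)$ is smooth away from the nonzero lattice points. Its conjugate is a meromorphic function plus a multiple of $\bar z$. Hence $f=\partial_z\overline{\mathcal K}$ is meromorphic and doubly periodic, and the conjugate velocity of a mean-zero vorticity is holomorphic off its support. For both $\mathcal K$ and the planar kernel,

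$$\|\mathcal K*\omega\|_\infty\le C\|\omega\|_1^{1/2}\|\omega\|_\infty^{1/2}. \tag{2.1}$$

Choose points $a_\pm$ at distance $2$, with $|\operatorname{Re}a_\pm-\pi|\le1/10$, such that

$$b_0=\mathcal K(\cdot-a_+)-\mathcal K(\cdot-a_-)$$

satisfies $\partial_y\operatorname{Re}b_0(0)\ne0$. A small translation achieves this, because $\bar b_0$ is meromorphic with poles. Fix $T\in(0,1/2)$ so that $\partial_y\operatorname{Re}b_0\neq0$ on $\overline{B(0,2T)}$.

Constants $C,c>0$, including those in exponents, depend only on these choices and on fixed cutoff functions. We choose, in order, a small $\gamma>0$, a large integer $A$, and a large integer $R_0$. Only $R_0$ depends on $\delta$.

For $k\ge0$, suppressing the index $k$, define

$$R=R_k,\quad K=R^A,\quad N=K^A,\quad H=N^A,\quad w=H^{-A},\quad r=w^A,\quad \varepsilon=r^A,$$

$$R_{k+1}=\varepsilon^{-A(k+1)},\qquad \tau=R^{-2},\qquad \eta=H^{-1/2},\qquad d=\varepsilon^{1/2}.$$

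Since $A$ is large, each of $R,K,N,H,w^{-1},r^{-1},\varepsilon^{-1},R_{k+1}$ dominates every power of its predecessors that occurs below. We use this without comment. Also $R_{k-1}\ge R_0^k$, so for large $R_0$,

$$\log(1/\varepsilon_{k+1})=A^{20}k(k+1)\log R_{k-1}\le R_{k-1}^{1/2}\qquad(k\ge1). \tag{2.2}$$

### The vortices

A *vortex* of generation $k$, with circulation $\Gamma$ and centre $X$, is the vorticity $\Gamma(\pi\varepsilon^2)^{-1}\mathbf 1_{B(X,\varepsilon)}$. Generation $0$ consists of two vortices with circulations $\pm\gamma$ at $a_\pm$.

Generation $k\ge1$ consists of $R$ *clusters* of $N$ *dipoles* each. Place the dipole centres on the real axis from right to left, starting at $0$, generation after generation. Neighbours within a cluster are $w_k$ apart. Each cluster of generation $k$ is followed by a gap of length $\tau_k$. The whole train has length $O(R_1^{-1})$.

Number the dipoles of generation $k$ by $j=1,\dots,RN$, and call their centres $z_j$. Let $W_k(0,\cdot)$ be the conjugate velocity of the earlier generations. Set

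$$\Gamma_j=\frac KN(1+j\eta),\qquad U_j=\frac{\Gamma_j}{4\pi r},\qquad q_j=iU_j+1-\operatorname{Re}W_k(0,z_j).$$

Dipole $j$ consists of vortices with circulations $\pm\Gamma_j$ at $z_j^\pm=z_j\pm D_j/2$, where $D_j$ is determined by

$$q_j=-\frac{i\Gamma_j}{2\pi\bar D_j}. \tag{2.3}$$

Thus $D_j\approx-2r$. The dipole circles the torus vertically at the large speed $U_j$ and drifts to the right at speed about $1$.

**Lemma 1.** *Let $k\ge1$. Let $\sigma_j^\pm\le\varepsilon^{-2}$ be probability densities supported in $B(z_j,2r)$, where the $RN$ points $z_j$ are at least $w/2$ apart. Put $v_j=\Gamma_j\mathcal K*(\sigma_j^+-\sigma_j^-)$ and $s=A^{-6}/4$. Then*

$$\sum_{j:\,|z-z_j|\ge w/10}|\nabla^mv_j(z)|\le r^{1/2}\qquad(m\le4), \tag{2.4}$$

$$\Big\|\sum_jv_j\Big\|_2\le R^{-2},\qquad \Big\|\sum_jv_j\Big\|_{H^s}\le R^{-1}. \tag{2.5}$$

*Proof.* Each dipole has zero total circulation, so each term in (2.4) is at most $rw^{-C}$. This also holds for point vortices.

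Separating diagonal and off-diagonal terms in $-\iint G\,\omega\,\omega$ bounds the squared $L^2$ norm by

$$CRN(K/N)^2\log(1/\varepsilon)+C(RN)^2r^2w^{-2}\le R^{-4}.$$

The $H^1$ norm is at most $\varepsilon^{-2}=R^{2A^6}$. Interpolation gives the last bound. ∎

By induction and (2.4), $W_k(0,z_j)=O(\gamma)$, so Lemma 1 applies to every generation. Let $v_0^{\le n}$ be the velocity of generations $0,\dots,n$. Then $v_0^{\le n}$ converges in $H^s$ to a field $v_0$, and

$$\|v_0-v_0^{\le n}\|_2\le R_{n+1}^{-1},\qquad \|v_0^{\le n}\|_2^2\le C\log(1/\varepsilon_0). \tag{2.6}$$

Put $\nu_k=\varepsilon_k^{10}$.

**Standing assumption.** We have $\nu_{n+1}<\nu\le\nu_n$ for some $n\ge1$. The field $v$ is a mean-zero solution of the two-dimensional Navier–Stokes equations with

$$\|v(0)-v_0^{\le n}\|_2\le\nu^{50}. \tag{2.7}$$

We track only generations $0,\dots,n$. The number of their vortices, and each $\varepsilon_k^{-1}$ with $k\le n$, is at most $\nu^{-1/10}$.

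## 3. The cores stay concentrated

### Decomposition

For each tracked vortex $a$, with signed circulation $\Gamma_a$, let $\rho_a$ solve

$$\partial_t\rho_a+v\cdot\nabla\rho_a=\nu\Delta\rho_a,$$

starting from the uniform probability density on its disc. Then $0\le\rho_a\le(\pi\varepsilon^2)^{-1}$, with the $\varepsilon$ of its generation. Write

$$v=v^\flat+e,\qquad v^\flat=\mathcal K*\sum_a\Gamma_a\rho_a.$$

By (2.1), $\|v^\flat\|_\infty\le C\nu^{-1/5}$.

For $t>0$, $\omega_e=\operatorname{curl}e$ solves the same linear equation as $\rho_a$. Test it with the stream function of $e$. The contribution of $e$ to the drift cancels, leaving

$$\tfrac d{dt}\|e\|_2^2+\nu\|\omega_e\|_2^2\le\nu^{-1}\|v^\flat\|_\infty^2\|e\|_2^2\le\nu^{-2}\|e\|_2^2.$$

So $\|e\|_2\le C\nu^{50}$ on $[0,\nu^2]$, and $\|\omega_e\|_2^2\le C\nu^{97}$ at some time in that interval. Afterwards $\|\omega_e\|_2$ does not increase. Hence

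$$\|e(t)\|_2\le\nu^{40}\qquad(t\ge0). \tag{3.1}$$

Fix a smooth cutoff $0\le\chi\le1$ equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Starting from the initial centre, define $X_a(t)$ and the *core* $\sigma_a$ by

$$\chi_a=\chi\Big(\frac{\cdot-X_a}{d}\Big),\qquad \dot X_a=\int v\chi_a\rho_a,\qquad \sigma_a=\frac{\chi_a\rho_a}{\int\chi_a\rho_a}.$$

Put $\tilde v=\mathcal K*\sum_a\Gamma_a\sigma_a$.

The centres of dipole $j$ are now $z_j^\pm(t)$. They determine the midpoint $z_j(t)$, the difference $D_j(t)$, and $q_j(t)$ through (2.3). The vertical circle with abscissa $x_j=\operatorname{Re}z_j$ is its *lane*. We write $v_j$ for its contribution to $\tilde v$.

### Bootstrap assumptions

We work on a maximal interval $[0,t_*]\subset[0,T]$ on which the following hold.

- **(B1)** For every $a$, $\int_{|z-X_a|>d}\rho_a\le\nu^{30}$.
- **(B2)** The generation-$0$ centres are within $1/10$ of $a_\pm$. Every dipole satisfies $|x_j|\le1$ and $|q_j-iU_j|\le2$. The distance between consecutive lanes is between half and twice its initial value.

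Lemmas 3 and 5 strictly improve these assumptions, so $t_*=T$.

By (B1) and (2.1),

$$\|v^\flat-\tilde v\|_\infty\le\nu^{14},\qquad\|v-\tilde v\|_2\le C\nu^{14}. \tag{3.2}$$

Test the equation for $\rho_a$ with $\varphi\chi_a$. Terms containing derivatives of $\chi_a$ are controlled by (B1) and (3.1). This gives

$$\frac d{dt}\int\varphi\sigma_a=\int(\tilde v\cdot\nabla\varphi+\nu\Delta\varphi)\sigma_a+O\big(\nu^{10}\|\varphi\|_{C^1(B(X_a,2d))}\big). \tag{3.3}$$

In the same way, and then using (3.3) with linear $\varphi$,

$$\dot X_a=\int\tilde v\sigma_a+O(\nu^{10}),\qquad\int(z-X_a)\sigma_a=O(\nu^{10}). \tag{3.4}$$

### Stability of a core

Let $J(\sigma)=\iint\log|z-z'|\,\sigma(z)\sigma(z')$.

**Lemma 2.** *Let $\sigma\le(\pi\varepsilon^2)^{-1}$ be a compactly supported probability density on $\mathbb R^2$, and put*

$$\mathcal D=J(\sigma)-J\big((\pi\varepsilon^2)^{-1}\mathbf 1_{B(0,\varepsilon)}\big).$$

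*Then $\mathcal D\ge0$. If $\mathcal D\le1/128$, then $\sigma=\sigma_{\rm in}+\sigma_{\rm out}$, where $\sigma_{\rm in}$ is the restriction of $\sigma$ to a disc of radius $4\varepsilon$, and*

$$\|\sigma_{\rm out}\|_1\le\min(C\mathcal D,1/8),\qquad\|\sigma_{\rm in}-\sigma_*\|_1\le C\sqrt{\mathcal D}.$$

*Here $\sigma_*$ is the circular patch of height $(\pi\varepsilon^2)^{-1}$ with the same mass and centroid as $\sigma_{\rm in}$.*

*Proof.* Scale to $\varepsilon=1$. By Riesz's rearrangement inequality and the bathtub principle [17], the unit disc minimizes the interaction energy of every nondecreasing radial kernel. Apply this to $\log t$ and to $\log t-\min(t,8)^2/128$. We obtain $\mathcal D\ge0$ and

$$\iint\min(|z-z'|,8)^2\sigma\sigma\le1+128\mathcal D\le2.$$

Choose $z_0$ with $\int\min(|z-z_0|,8)^2\sigma\le2$. Then $B(z_0,2)$ has mass at least $1/2$, and the mass $m$ outside $B(z_0,4)$ is at most $1/8$.

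Let $\sigma_{\rm in}=\sigma\mathbf 1_{B(z_0,4)}$, with centroid $z_*$. Its second moment about $z_*$ is $(1-m)^2/2+I$, where

$$I=\int\big||z-z_*|^2-(1-m)\big|\,|\sigma_{\rm in}-\sigma_*|\ge c\|\sigma_{\rm in}-\sigma_*\|_1^2.$$

The inequality uses $|\sigma_{\rm in}-\sigma_*|\le1/\pi$.

Now count pairs inside $B(z_0,4)$, and pairs with one point in $B(z_0,2)$ and the other outside $B(z_0,4)$. This gives

$$1+128\mathcal D\ge(1-m)^3+2(1-m)I+4m\ge1+m+I.\qquad∎$$

**Lemma 3.** *On $[0,t_*]$, (B1) holds with $\nu^{35}$ in place of $\nu^{30}$.*

*Proof.* Fix a vortex, omit its index, and use the coordinate $\zeta=z-X(t)$. We have $r\le|\Gamma|\le1$, and no other core meets $B(X,r/2)$.

*Step 1: the external field.* For $|\zeta|\le r/8$ define

$$\Phi(\zeta,z)=G(\zeta-z)-\frac{\chi(4z/r)}{2\pi}\log|\zeta-z|,\qquad \Psi(t,\zeta)=\int\Phi(\zeta,z)\operatorname{curl}v(t,X+z)\,dz.$$

The kernel $\Phi$ is smooth, with derivatives of each fixed order bounded by $r^{-C}$. Since $\Delta_\zeta\Phi$ is constant, $\Psi$ is harmonic. By (2.6), $\|v\|_2^2\le r^{-1}$. Integration by parts therefore bounds the spatial derivatives of $\Psi$ by $r^{-C}$.

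Let $\psi=(2\pi)^{-1}\log|\cdot|*\sigma$. By (3.2),

$$\tilde v=\nabla^\perp(\Gamma\psi+\Psi)+O(\nu^{10})\qquad\text{for }|\zeta|\le r/8.$$

Since $\int\nabla\psi\,\sigma=0$, (3.4) gives $|\dot X|\le r^{-C}$. The weak formulation of Navier–Stokes involves only $v$ and $v\otimes v$. It therefore bounds $\partial_t\Psi$ and its spatial derivatives by $r^{-C}$ as well.

Put $P=\Psi-\Psi(t,0)-\nabla\Psi(t,0)\cdot\zeta$ and $Y=\int\nabla^\perp P\,\sigma$. Then

$$\tilde v-\dot X=\nabla^\perp(\Gamma\psi+P)-Y+O(\nu^{10}). \tag{3.5}$$

*Step 2: the energy deficit.* Apply Lemma 2 with radius $\varepsilon(1+2\nu^{30})^{-1/2}$, which accounts for the normalization of $\sigma$. Initially $\mathcal D\le\nu^{30}$.

While $\mathcal D\le1/128$, every harmonic $h$ on $B(0,r/8)$ with $h(0)=0$ satisfies

$$\Big|\int h\sigma\Big|\le C\|h\|_{C^2}\big(\varepsilon^2\sqrt{\mathcal D}+\varepsilon\mathcal D+\nu^{10}\big). \tag{3.6}$$

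To see this, normalize $\|h\|_{C^2}=1$ and remove the linear part of $h$ using (3.4). The centroid $\zeta_*$ of $\sigma_{\rm in}$ is $O(d\mathcal D+\nu^{10})$. The pieces $\sigma_{\rm out}$ and $\sigma_{\rm in}-\sigma_*$ contribute $O(d^2\mathcal D)$ and $O(\sqrt{\mathcal D}(\varepsilon+|\zeta_*|)^2)$. By the mean value property, $\sigma_*$ contributes $O(|\zeta_*|^2)$. This proves (3.6).

Apply (3.3) to $\Gamma\psi+P$. The transport term from (3.5) vanishes up to the stated error, because $\int\nabla\psi\,\sigma=0$ and $Y\perp\int\nabla P\,\sigma$. Thus

$$\frac d{dt}\Big(\frac\Gamma{4\pi}J(\sigma)+\int P\sigma\Big)=\int\partial_tP\,\sigma+\nu\Gamma\int\sigma^2+O(\nu^9).$$

Integrate in time, and use (3.6) for $P$ and $\partial_tP$. Since $\nu\le\varepsilon^{10}$, the running supremum $\mathcal D^*$ satisfies

$$\mathcal D^*\le r^{-C}\big(\varepsilon^2\sqrt{\mathcal D^*}+\varepsilon\mathcal D^*+\varepsilon^4\big).$$

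By continuity, $\mathcal D\le r^{-C}\varepsilon^4$ throughout $[0,t_*]$. Then (3.6) gives $|Y|\le r^{-C}\varepsilon^4$.

*Step 3: confinement.* On the annulus $d/8\le|\zeta|\le d$,

$$\nabla\psi=\frac{\zeta}{2\pi|\zeta|^2}+O(r^{-C}\varepsilon).$$

Indeed, $\sigma_{\rm out}$ contributes $O(\sqrt{\mathcal D}/\varepsilon)$ by (2.1), and $\sigma_{\rm in}-\sigma_*$ contributes $O(\sqrt{\mathcal D}/d)$. The patch $\sigma_*$ acts as a point mass $1-O(\mathcal D)$ at $\zeta_*$.

The function $\varrho=\log|\zeta|+2\pi P/\Gamma$ is harmonic on the annulus. It differs from $\log|\zeta|$ by $O(r^{-C}d^2)$, and $|\nabla\varrho|\le C/d$. By (3.2) and (3.5),

$$v^\flat-\dot X=\frac\Gamma{2\pi}\nabla^\perp\varrho+O(r^{-C}\varepsilon).$$

Hence $|\partial_t\varrho+(v^\flat-\dot X)\cdot\nabla\varrho|\le r^{-C}d\le1/20$.

Let $\kappa$ increase from $0$ to $1$ on $[0,1]$, with $\kappa'(t)=ct^{100}(1-t)^{100}$, and be constant on either side. Set

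$$\varphi=\kappa\big(\varrho-\log(d/4)-t/10\big),$$

extended by $0$ inside the annulus and by $1$ outside it. Since $|\kappa''|\le C(\kappa')^{0.99}$, Young's inequality gives, in the fixed frame,

$$(\partial_t+v^\flat\cdot\nabla+\nu\Delta)\varphi\le-\frac{\kappa'}{20}+\frac{C\nu}{\varepsilon}(\kappa')^{0.99}\le C(\nu/\varepsilon)^{100}.$$

Therefore

$$\frac d{dt}\int\varphi\rho\le C(\nu/\varepsilon)^{100}+Cd^{-1}\|e\|_2\|\rho\|_2\le\nu^{35}.$$

The integral vanishes initially, and $\varphi=1$ for $|\zeta|\ge d$. ∎

## 4. The dipoles keep their lanes

Fix $1\le k\le n$. Let $W=W_k(t,z)$ be the conjugate velocity of the cores of generations below $k$.

Consider the strip between $x=-2$ and the line $\tau_{k-1}/4$ to the left of the last lane of generation $k-1$. For $k=1$, take the strip $|x|\le2$. It contains all lanes of generations at least $k$. On it, $W$ is holomorphic, and $W$ and its first four derivatives are $O(\gamma)$, by (2.4). A prime denotes $\partial_z$.

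**Lemma 4.** *On this strip, $|\partial_tW|+|\partial_tW'|\le R$. Moreover, $\partial_tW$ changes by $O(r^{1/11})$ when $(t,z)$ changes by $O(r^{1/2})$.*

*Proof.* On the earlier cores, $|\tilde v|\le\varepsilon_{k-1}^{-C}$ by (2.1) and (2.4). So (3.3) gives the first claim.

In the resulting formula for $\partial_tW$, discard the viscous term and the velocity of generations at least $k$. In the remaining velocity, replace $\mathcal K$ by $\mathcal K_\mu=(1-\chi(\cdot/\mu))\mathcal K$, where $\mu=r^{1/10}$. Since $\|\mathcal K-\mathcal K_\mu\|_1\le C\mu$, the total error is $O(R\mu)\le r^{1/11}$. What remains is

$$\sum_{a,b}\Gamma_a\Gamma_b\iint\mathcal K_\mu(z_1-z_2)\cdot\nabla_{z_1}\overline{\mathcal K}(z-z_1)\,\sigma_a(z_1)\sigma_b(z_2),$$

summed over the earlier vortices. Its spatial Lipschitz constant is at most $R$. By (3.3), its Lipschitz constant in time is at most $R\mu^{-3}\le r^{-1/3}$. ∎

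Let $\langle\cdot\rangle$ denote the average in $y$, and define

$$F_k(t,x)=2\operatorname{Re}\langle\bar WW'\rangle.$$

Then $|F_k|+|\partial_xF_k|\le C\gamma^2$.

**Lemma 5.** *Each dipole of generation $k$ satisfies*

$$q_j=iU_j+1+O(\gamma),\qquad\dot z_j=iU_j+1+O(\gamma),$$

$$\dot x_j(t)=1+\int_0^tF_k(t',x_j(t'))\,dt'+O(r^{1/11}). \tag{4.1}$$

*Distances between consecutive lanes stay between $0.9$ and $1.1$ times their initial values. The generation-$0$ centres move with speed $O(\gamma)$.*

*Proof.* Since $\mathcal K$ is odd, self-interaction cancels in (3.4). This gives the last assertion.

For a vortex $a$ of generation $k$, replace the cores of that generation by point masses, at a cost $dr^{-C}$. Discard later generations using (2.4). We get

$$\dot X_a=\overline{W(X_a)}+\sum_{b\ne a\text{ in generation }k}\Gamma_b\mathcal K(X_a-X_b)+O(r^{20}).$$

Fix $j$ and omit that index where possible. Let $\mathcal W$ be $W$ plus the conjugate velocity of the other point dipoles of generation $k$. The two vortices of dipole $j$ induce the same velocity $-\Gamma_j\mathcal K(D)=q+O(r)$ on each other. Taylor expansion about their midpoint gives

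$$\dot z=q+\overline{W(z)}+O(r^{1/2}),\qquad \dot{\bar D}=\mathcal W'(z)D+O(r^3).$$

By (2.3), $D/\bar D=-q/\bar q$. Therefore

$$\dot q=(q^2/\bar q)\,\mathcal W'(z)+O(r).$$

Set $Q=q+W(t,z)$ and $V=\operatorname{Re}Q$. Then $V(0)=1$ and $\dot x=V+O(r^{1/2})$. By (B2),

$$q/\bar q=-1+O(1/U_j),\qquad D_l=-2r\big(1+O(1/U_l)\big).$$

Use these together with the identity $q^2/\bar q+q=2(\operatorname{Re}q)\,q/\bar q$. The terms of size $U_j$ cancel, and

$$\dot Q=-2VW'+WW'+2\bar WW'+\partial_tW-\frac i{2\pi}\sum_{l\ne j}\Gamma_j\Gamma_l\,f'(z_j-z_l)+O(r^{1/2}). \tag{4.2}$$

In particular, $|\dot Q|\le w^{-C}$.

To average the first four terms, split time into intervals of length $2\pi/U_j\le r^{1/2}$. On one starting at $t_1$,

$$z(t)=z(t_1)+iU_j(t-t_1)+O(r^{1/2}).$$

By Lemma 4, freezing $V$, $x$ and the explicit time variable costs $O(r^{1/11})$ per unit time. So these terms may be replaced by their averages in $y$.

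Holomorphy and periodicity give $\langle W'\rangle=\langle WW'\rangle=0$, and show that $\langle W\rangle$ is independent of $x$. Also $\operatorname{Re}\langle W\rangle=0$, since the velocity has a periodic stream function.

For the term with index $l$, use intervals of length $2\pi/|U_j-U_l|\le r^{1/2}$. Since $f'=-i\partial_yf$ has zero average in $y$, these terms contribute $O(w^{-C}r^{1/2})$ in total. So do the incomplete final intervals.

It follows that $Q(t)=Q(0)+O(\gamma)$ and that (4.1) holds.

Finally, let $h(t)$ be the distance from a lane of generation $k$ to the next lane, so $h(0)\ge w$. If the next lane belongs to generation $k+1$, then $F_{k+1}-F_k=O(r^{1/2})$ on it, by (2.4). In either case (4.1) and (B2) give

$$|\dot h|\le C\gamma^2h(0)+Cr^{1/11}\le h(0)/10.\qquad∎$$

This closes the bootstrap. All the preceding estimates hold on $[0,T]$.

## 5. A cluster acts as a strong shear

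### One ideal dipole

A point dipole with vortices at $\mp1$, moving upward at unit speed, has velocity

$$\mathsf u(Z)=2i\Big(\frac1{\bar Z+1}-\frac1{\bar Z-1}\Big).$$

In this section $s$ denotes rescaled time. For real $h\ne0$, let $Z_h$ solve

$$\frac{dZ}{ds}=\mathsf u(Z)-i,\qquad Z_h(s)+is\to h\quad(s\to-\infty).$$

**Lemma 6.** *The orbit stays at distance at least $c$ from $\pm1$. As $s\to+\infty$, $Z_h(s)+is\to h+ig(h)$ for a real function $g$, smooth on $h\neq0$. Moreover,*

$$\int(1+|Z_h|)^{-2}ds\le C\log(2+1/|h|), \tag{5.1}$$

$$|g^{(m)}(h)|\le C|h|^{-1-m}\quad(m\le2),\qquad g''(h)\ge\frac c{h^2}-\frac C{1+h^2}. \tag{5.2}$$

*Proof.* By symmetry take $h>0$. The orbit lies in $x>0$, on the level $h$ of the stream function

$$\psi=x-\log\frac{|Z+1|^2}{|Z-1|^2}.$$

Since $\psi\to-\infty$ at $Z=1$, it stays away from the vortices. The only stagnation points are the nondegenerate saddles $\pm i\sqrt3$. The level set is therefore regular. It has exactly two ends, both asymptotic to $x=h$, so the orbit runs from the upper end to the lower one. The number $g(h)$ is its time delay.

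For large $h$, (5.1) and the upper bounds in (5.2) follow from the orbit's integral equation and its first two derivatives in $h$, using $|\nabla^m\mathsf u|\le C|Z|^{-2-m}$. On compact subsets of $(0,\infty)$ the dependence on $h$ is smooth.

As $h\downarrow0$, the orbit follows the imaginary axis to $i\sqrt3$, then the arc $y^2=2x\coth(x/2)-x^2-1$ to $-i\sqrt3$, then the axis again. The contribution to $g$ from outside fixed neighbourhoods of the saddles is smooth up to $h=0$.

Near a saddle, choose analytic Morse coordinates with $\psi=\alpha\beta$. The transit time is

$$\int_{h/c}^c\mu(\alpha,h/\alpha)\,\frac{d\alpha}\alpha,$$

with $\mu$ analytic and positive. Integrating its power series shows that

$$g(h)=-g_1(h)\log h+g_2(h),$$

where $g_1,g_2$ are smooth up to $0$ and $g_1(0)>0$. The remaining claims follow. ∎

### One cluster

From now on a *particle* is a trajectory of $\tilde v$. This field has bounded vorticity, so its flow is unique and preserves area.

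**Proposition 7.** *Fix a cluster of generation $k\le n$ and a time $t_0\le0.9T$. Consider the strip of points at distance between $w$ and $3w$ to the right of its first lane at time $t_0$. Outside a subset of area $CK^{-1/4}w$, each particle starting in this strip has an exit time $t_1\le t_0+CNw$ with these properties.*

1. *It moves by at most $CNw$ during $[t_0,t_1]$. It ends at distance between $w/5$ and $w/3$ to the left of the last lane.*
2. *During this time, $|\nabla\tilde v|+|\nabla^2\tilde v|\le r^{-C}$ within distance $r^2$ of it.*
3. *The Jacobian of the flow from $t_0$ to any $t\le t_1$ has norm at most $H^C$. At $t_1$ it equals*
$$\begin{pmatrix}1&0\\S&1\end{pmatrix}+O(w^{1/3}),\qquad|S|\ge K^{1/4}.$$

*Proof.* Tile the strip by rectangles of width $Hr$ and height at most $r$. We show that the exceptional fraction of each rectangle is $O(K^{-1/4})$.

*Step 1: a reference curve.* Start a curve $\mathsf c(t)$ at the lower left corner. Treat the dipoles of the cluster from right to left. During the interval $I_j$ assigned to dipole $j$, let $\mathsf c$ follow $\tilde v-v_j$. End $I_j$ when $x_j-\operatorname{Re}\mathsf c=w/4$.

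By (2.4) and Lemma 5, $|I_j|\le Cw$. During $I_j$ the curve stays at least $w/4$ from every other lane, and $\tilde v-v_j$ is $O(\gamma)$ in $C^2(B(\mathsf c,w/10))$. Let $t_1$ be the end of the last interval.

A *pass* is a subinterval of $I_j$ on which $\operatorname{Im}(z_j-\mathsf c)$ runs from $-\pi$ to $\pi$, modulo $2\pi$. There are at most $Hw/r$ passes in total. Parametrize pass $p$ by

$$s=\operatorname{Im}(z_j-\mathsf c)/r\in[-\pi/r,\pi/r].$$

Its *pole* $h_p$ is the value of $\operatorname{Re}(z_j-\mathsf c)/r$ at $s=0$.

We have $\dot{\mathsf c}=\overline{W_k(t,\mathsf c)}+O(r^{1/2})$. So (4.1) and Lemma 4 give

$$\dot x_j-\operatorname{Re}\dot{\mathsf c}=V_*+O(RNw)$$

throughout the crossing, with a single constant $V_*\in[0.9,1.1]$. Consecutive poles of dipole $j$ therefore differ by $\ell_j(1+O(w^{2/3}))$, where

$$\ell_j=\frac{\ell}{1+j\eta},\qquad\ell=\frac{8\pi^2V_*N}{K}.$$

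These poles run from below $-w/(2r)$ to above $w/(5r)$. Hence there are phases $\phi_j$ such that every point of $(\phi_j+\ell_j\mathbb Z)\cap[-2H,2H]$ is within $w^{1/2}$ of a pole. We need no information about the phases.

*Step 2: one pass.* Write the particle as $\mathsf c+r\zeta$, and put $Z=\zeta-h_p-is$. For $|\zeta|\le2H^2$ and $|Z\pm1|\ge c/2$,

$$\frac{d\zeta}{ds}=\mathsf u(Z)+\mathcal E(s,\zeta),\qquad|\mathcal E|+|\nabla_\zeta\mathcal E|\le H^4\Big(\frac r{(1+|Z|)^2}+r^2\Big). \tag{5.3}$$

To check this, note that $1/U_j\le Hr$. There are four sources of error.

- The core size and the errors in $D_j$ and $ds/dt$ contribute $O((d/r+1/U_j)(1+|Z|)^{-2})$.
- The rescaled lateral drift of the dipole is $O(|s|/U_j)=O(H^3r(1+|Z|))$. It multiplies $|\nabla\mathsf u|\le C(1+|Z|)^{-3}$.
- The smooth part of the periodic kernel contributes $O(r^2)$.
- The variation of $\tilde v-v_j$ contributes $O(r|\zeta|/U_j)=O(H^3r^2)$.

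The gradients obey the same final bounds.

Suppose the pass begins at $\zeta$, with $|\zeta|\le H^2$ and $|\operatorname{Re}\zeta-h_p|\ge1/H$. Compare with the ideal orbit having this incoming position. Truncating that orbit at $|s|=\pi/r$ costs $O(r)$.

By (5.1), the integral of the error in (5.3) is at most $H^Cr$. The Gronwall factors for the equation and its linearization are at most $H^C$. So the pass map is

$$\zeta\mapsto\zeta+ig(\operatorname{Re}\zeta-h_p)+O(H^Cr), \tag{5.4}$$

with the same error in its derivative. Intermediate Jacobians are at most $H^C$, and the particle stays at least $cr$ from the cores.

The incomplete passes at the ends of $I_j$ occur at distance at least $w/5$ from the lane. Each gives the identity up to $O(r^{1/2})$ in $C^1$.

*Step 3: composition.* Let $x\in[0,H]$ be the initial value of $\operatorname{Re}\zeta$. Discard those $x$ within $2/H$ of a pole. There are at most $CKH$ poles in $[-1,H+1]$, so this removes a fraction $CK/H$.

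For the remaining $x$, the spacing of the poles and (2.2) give

$$\sum_p|x-h_p|^{-m}\le CNH^m\qquad(m=1,2,3). \tag{5.5}$$

The errors from all complete and incomplete passes sum to at most $w^{1/2}$. By induction using (5.2), (5.4) and (5.5), at the start of every pass

$$|\operatorname{Re}\zeta-x|\le w^{1/2},\qquad|\zeta|\le H^2.$$

Thus Step 2 applies throughout, and properties 1 and 2 follow.

The derivatives of the ideal maps in (5.4) are lower triangular shears, whose strengths add. By (5.5), every partial product has norm at most $H^3$. Expand the true product in powers of the errors. It differs from the product of the shears by at most

$$\sum_{m\ge1}H^{3(m+1)}w^{m/2}.$$

Replacing each $\operatorname{Re}\zeta$ by $x$ costs at most $H^4w^{1/2}$. This proves property 3, apart from the lower bound, with

$$S(x)=\sum_pg'(x-h_p).$$

*Step 4: most points are close to a pole.* Put $\rho=K^{-3/4}$ and $\vartheta=\rho/\ell$. Let $\Lambda$ be the $1$-periodic tent function of height $1$ and half-width $\vartheta$. Its Fourier coefficients satisfy

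$$\hat\Lambda\ge0,\qquad\sum_m\hat\Lambda(m)=1,\qquad\hat\Lambda(0)=\vartheta,\qquad\hat\Lambda(m)\le\frac1{\vartheta m^2}.$$

Set $\Lambda_j(x)=\Lambda((x-\phi_j)/\ell_j)$.

For $j\ne l$ and nonzero integers $m,m'$ of size at most $H^{1/4}$,

$$|m/\ell_j-m'/\ell_l|\ge\eta/\ell.$$

For $m=m'$ this is immediate. For $m\neq m'$ it follows from $H^{1/4}RN\eta\ll1$.

Truncating the Fourier series at $H^{1/4}$ therefore bounds the average of $(\Lambda_j-\vartheta)(\Lambda_l-\vartheta)$ over $[0,H]$ by

$$\frac{C\ell}{\eta H}+\frac C{\vartheta H^{1/4}}\le N^{-2}.$$

The average of $(\Lambda_j-\vartheta)^2$ is at most $C\vartheta$, and $N\vartheta\ge cK^{1/4}$. By Chebyshev's inequality, $\sum_j\Lambda_j$ vanishes on a fraction at most $CK^{-1/4}$ of $[0,H]$. Every other point is within $2\rho$ of a pole.

*Step 5: the shear is large.* Put $\mathcal M(x)=\sum_p(1+(x-h_p)^2)^{-1}$. Its average over $[0,H]$ is at most $CK$.

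Cover the points within $2\rho$ of a pole by at most $CKH$ intervals of length at most $2\rho$. Choose each to have a pole as an endpoint and none in its interior. Discard the intervals on which $\mathcal M>K^{5/4}$ everywhere. By Markov's inequality this removes a fraction $CK^{-1/4}$.

On each remaining interval, $\mathcal M\le CK^{5/4}$ throughout. So (5.2) gives

$$S'\ge c\rho^{-2}-CK^{5/4}\ge cK^{3/2}.$$

The set where $|S|<K^{1/4}$ thus has length at most $CK^{-5/4}$ in each interval. Its total length is at most $CHK^{-1/4}$. ∎

## 6. Stretching implies dissipation

Let $E$ be the disc with centre $(T/2,0)$ and radius $T/8$. Fix a nonzero $\phi\in C_c^\infty(E)$ with $0\le\phi\le1$, and fix $M\ge1$.

Let $b$ be a continuous divergence-free field, uniformly log-Lipschitz in space. Let $\tilde\theta$ solve

$$L\tilde\theta:=(\partial_t+b\cdot\nabla-\nu\Delta)\tilde\theta=0,\qquad\tilde\theta(0)=\phi\,e^{i\lambda y}.$$

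Along the trajectory $z_a(t)$ of $b$ starting at $a$, define

$$\dot\xi=-(\nabla b)^{\mathsf T}\xi,\qquad\xi(0)=(0,\lambda),\qquad\Sigma(t)=\nu\int_0^t|\xi|^2.$$

Call $a$ *good* if there is $t_a\le T$ such that, with $m(t)=\min_{[t,t_a]}|\xi|$, the following hold for $t\le t_a$:

- **(G1)** $|\xi|\le m^{1.01}$.
- **(G2)** $|\nabla b|+|\nabla^2b|\le m^{0.01}$ on $B(z_a(t),m^{-1/2})$.
- **(G3)** $\Sigma(t_a)\ge M$.

**Lemma 8.** *If $\mathcal G\subset E$ is a measurable set of good points, then*

$$\|\tilde\theta(T)\|_2^2\le|E\setminus\mathcal G|+Ce^{-2M}+o(1).$$

*Here $o(1)\to0$ as $\lambda\to\infty$ with $M$ fixed, uniformly in $b$ and $\nu$.*

*Proof.* *Step 1: comparison with a damped plane wave.* Fix a good point $a$, and consider times with $\Sigma\le M$. The function $m$ is Lipschitz and nondecreasing, and $m\ge\lambda^{0.99}$ by (G1). Put

$$\zeta=z-z_a(t),\qquad\alpha=\xi\cdot\zeta,\qquad\beta=m^{7/4}\frac{\xi^\perp\cdot\zeta}{|\xi|^2},\qquad P=\lambda^{1/20}.$$

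In the tube $|\alpha|\le P$, $|\beta|\le1$, we have $|\zeta|\le m^{-0.7}$. Let $\mathsf A=\nabla b(t,z_a(t))$. By (G2), in this tube

$$b(t,z)-\dot z_a=\mathsf A\zeta+O(m^{-1.39}).$$

Hence $L\alpha=O(m^{-0.38})$.

Since $\mathsf A$ is traceless, $\dot\xi^\perp=\mathsf A\xi^\perp$. For $\mathsf n=\xi^\perp/|\xi|^2$, differentiating $\mathsf n\cdot\xi^\perp=1$ shows that $\dot{\mathsf n}+\mathsf A^{\mathsf T}\mathsf n$ is parallel to $\xi$. Its size is $O(|\mathsf A|/|\xi|)$. Therefore

$$L\beta=\frac74\frac{\dot m}m\beta+O\big(m^{7/4}(Pm^{-1.99}+m^{-2.39})\big)=\frac74\frac{\dot m}m\beta+O(m^{-0.18}).$$

Also $\nu|\nabla\alpha|^2=\dot\Sigma$ and $\nu|\nabla\beta|^2\le m^{-1/2}\dot\Sigma$.

Define

$$\Theta=\tilde\theta(0,a)\,e^{i\alpha-\Sigma},\qquad \mathcal B=\frac{2\alpha^2}{P^2}+2\beta^2+\frac{8\Sigma+1+t}{P^2}.$$

Then $L\Theta=i\Theta L\alpha$. Using $\dot m\ge0$, for large $\lambda$ we get

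$$L\mathcal B\ge P^{-2}-Cm^{-0.18}\ge|L\Theta|.$$

On the lateral boundary of the tube, $\mathcal B>2\ge|\tilde\theta-\Theta|$. Initially, $|\tilde\theta-\Theta|\le C|\zeta|\le\mathcal B$.

Apply the weak maximum principle to the real part of each unit complex multiple of $\tilde\theta-\Theta$. It gives $|\tilde\theta-\Theta|\le\mathcal B$ in the tube. In particular,

$$|\tilde\theta-\Theta|\le CMP^{-2}=o(1)\qquad\text{on }B(z_a(t),3/|\xi|). \tag{6.1}$$

*Step 2: summing the dissipation.* Let $\mathcal G_t$ consist of those $a\in\mathcal G$ with $\phi(a)\ge e^{-M}$ for which $\Sigma$ has not yet exceeded $M$ at time $t$. Put $B_a=B(z_a(t),1/|\xi_a(t)|)$.

Rescale (6.1) to the unit disc. Lower semicontinuity of the Dirichlet integral gives, uniformly for $a\in\mathcal G_t$,

$$\frac1{|B_a|}\int_{B_a}|\nabla\tilde\theta|^2\ge(1-o(1))\,\phi(a)^2e^{-2\Sigma_a}|\xi_a|^2. \tag{6.2}$$

Suppose $B_a$ and $B_{a'}$ meet, with $|\xi_a|\le|\xi_{a'}|$. Then $B_{a'}\subset3B_a$. By (6.1), the two plane waves differ by $o(1)$ on $B_{a'}$. Their amplitudes are at least $e^{-2M}$, so $|\xi_a-\xi_{a'}|=o(|\xi_{a'}|)$.

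Thus all the discs containing a given point $z$ have the same radius, up to a factor $1+o(1)$. Since the flow preserves area,

$$\int_{\mathcal G_t}\frac{\mathbf 1_{B_a}(z)}{|B_a|}\,da\le1+o(1).$$

Multiply (6.2) by $2\nu$ and integrate in $a$ and $t$. As $\dot\Sigma_a=\nu|\xi_a|^2$, (G3) yields

$$2\nu\int_0^T\|\nabla\tilde\theta\|_2^2\,dt\ge(1-o(1))(1-e^{-2M})\int_{\mathcal G\cap\{\phi\ge e^{-M}\}}\phi^2.$$

The energy equality finishes the proof. ∎

**Proposition 9.** *Take $b=\tilde v$ and $\lambda=2^{R_0}$. If $R_0$ is large depending on $M$, then all points of $E$ outside a set of area $CR_1^{-1}$ are good. This holds for every $\nu$ and $v$ in the standing assumption.*

*Proof.* *Step 1: the itinerary.* For each cluster of generation $k\le n$, apply Proposition 7 at every time $t_0\in w_k\mathbb Z\cap[0,0.9T]$. Remove the particles that lie in one of the exceptional sets at the corresponding time. By area preservation, the initial points removed have area at most

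$$C\sum_{k\ge1}R_kK_k^{-1/4}\le CR_1^{-1}.$$

Follow a remaining particle. Its *entry time* for a cluster is the first such grid time at which it lies in that cluster's strip. Before the first entry, and between each exit and the next entry, call it *free*.

Estimate (2.4) applies to every dipole near a free particle. There, in $C^2$,

$$\tilde v=\gamma b_0+O(\gamma^2). \tag{6.3}$$

The next lane approaches at relative speed between $0.9$ and $1.1$, so the particle cannot skip its strip. The first entry occurs before $0.7T$. The free period after a cluster of generation $k$ lasts between $\tau_k/2$ and $2\tau_k$. After the last cluster of generation $n$, let the particle run for time $\tau_n$, and call the resulting time $t_a$.

These durations sum to at most $0.7T+CR_1^{-1}<0.9T$. The total displacement is $O(\gamma+R_1^{-1})$, so the particle stays in $B(0,2T)$. By (6.3), during free periods $\partial_y\tilde v_x$ has a fixed sign and size at least $c\gamma$.

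*Step 2: growth.* We claim that at every entry into a cluster of generation $k$,

$$|\xi_y|\ge R_k^{-3}|\xi|. \tag{6.4}$$

This holds at the first entry, since until then $\xi=(0,\lambda)+O(\gamma\lambda)$.

Suppose (6.4) holds at some entry. Covectors evolve by the inverse transpose of the Jacobian, which has determinant one. By Proposition 7, the value at exit is

$$\xi'=(\xi_x-S\xi_y,\ \xi_y)+O(w^{1/3}|\xi|).$$

So $|\xi'_x|\ge R^5|\xi|$ and $|\xi'_y|\le2|\xi|$.

During the following free period, $\xi(t)=\xi'+O(\tau|\xi'|)$ and

$$\dot\xi_y=-\partial_y\tilde v_x\,\xi_x-\partial_y\tilde v_y\,\xi_y.$$

The value $\xi''$ at its end therefore satisfies

$$|\xi''_y|\ge(c\gamma R^{-2}-CR^{-4})|\xi'|\ge R^{-3}|\xi''|.$$

This proves (6.4) by induction. It also shows that $|\xi|$ at least doubles from each entry to the next.

*Step 3: verification of (G1)–(G3).* Let $\Xi$ be the value of $|\xi|$ at an entry in generation $k$. By Step 2 and the choice of $\lambda$, we have $\Xi\ge2^{R_{k-1}-1}$. By (2.2), $\Xi$ exceeds any fixed power of $1/r_{k+1}$.

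Until the next entry, $|\xi|/\Xi\in[H^{-C},H^C]$. Hence

$$\Xi^{0.999}\le|\xi|\le\Xi^{1.001}.$$

Since the entry values increase, $m\ge\Xi^{0.999}$ on this period. This gives (G1). Property 2 of Proposition 7 and (6.3) give (G2). The initial free period is treated in the same way, with $\Xi$ comparable to $\lambda$.

Finally, the last free period and (2.2) give

$$\Sigma(t_a)\ge\varepsilon_{n+1}^{10}\,\tau_n\,4^{R_n}\ge e^{-10\sqrt{R_n}}R_n^{-2}4^{R_n}\ge M.\qquad∎$$

## 7. Proof of the theorem

Let $\theta$ solve the scalar equation with the true velocity $v$ and datum $\phi e^{i\lambda y}$. Let $\tilde\theta$ solve it with drift $\tilde v$ and the same datum. Since $|\theta|\le1$, the energy estimate and (3.2) give

$$\frac d{dt}\|\theta-\tilde\theta\|_2^2\le\nu^{-1}\|v-\tilde v\|_2^2\le C\nu^{27}.$$

Choose $M$ large and then $R_0$ large. By Lemma 8 and Proposition 9,

$$\|\theta(T)\|_2^2\le\frac\delta6\|\phi\|_2^2\le\frac\delta2\|\phi\cos\lambda y\|_2^2$$

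whenever the standing assumption holds.

Define

$$u_0=(v_0,\theta_0),\qquad\theta_0=M_0\,\phi\cos\lambda y,$$

with $M_0$ so large that $\|v_0\|_2^2\le\frac\delta2\|\theta_0\|_2^2$. The third velocity component is $M_0\operatorname{Re}\theta$. Under the standing assumption, that component alone dissipates at least

$$(1-\delta/2)\|\theta_0\|_2^2\ge(1-\delta)\|u_0\|_2^2,$$

with norms now taken on $\mathbb T^3$. This is (1.2). It remains to check (2.7) in each case.

**Part 1.** If $\nu\in[\nu_n^n,\nu_n]$, then $\nu>\nu_{n+1}$. By (2.6), for $A\ge500$,

$$\|v_0-v_0^{\le n}\|_2\le\varepsilon_n^{A(n+1)}\le\varepsilon_n^{500n}\le\nu^{50}.$$

Uniqueness and smoothness were noted in Section 2.

**Part 2.** For $\nu_{n+1}<\nu\le\nu_n$, let $v_0^\nu$ be a mollification of $v_0^{\le n}$ within $\nu^{50}$ of it in $H^s$. Then (2.7) holds. The data $u_0^\nu=(v_0^\nu,\theta_0)$ are smooth and converge to $u_0$ in $H^s$.

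**Part 3.** Lemma 1 applies at every time, so $\tilde v$ is bounded in $L^\infty(0,T;H^s)$ uniformly in $\nu$. The equation bounds $\partial_tv$ in $H^{-3}$. By (3.2) and the Arzelà–Ascoli theorem, the fields $v^{\nu_k}$ are precompact in $C([0,T];L^2)$.

The third components are bounded in $L^\infty$ and equicontinuous in $H^{-2}$, so they are precompact in $C([0,T];L^2_{\rm weak})$. Along a subsequence, the products $v\otimes v$ and $v\theta$ pass to the limit. The limit is a weak Euler solution with datum $u_0$. The energy equality, (1.2) and weak lower semicontinuity give $\|u(T)\|_2^2\le\delta\|u_0\|_2^2$. ∎
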